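\documentclass[10pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}^2}
\newcommand{\Ball}{\mathbb{B}}
\newcommand{\p}{\partial}
\newcommand{\B}{\mathbf{B}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\tP}{\widetilde{P}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\gs}{g\mkern-8.5mu/}
\newcommand{\Uap}{U^{\mathrm{app}}}

\title{The Regularity Threshold for Rough Solutions\\ of the Relativistic Euler Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

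\begin{document}
\maketitle

\begin{abstract}
We determine how much regularity the sound waves of a three-dimensional relativistic fluid need when its vorticity and entropy are rough. Let the enthalpy and velocity belong to $H^N$, $N>2$, and let the vorticity and entropy gradient belong to $H^{\sigma-1}\cap C^{0+}$, $\sigma\ge N$. The H\"older condition is automatic if $\sigma>5/2$. We prove local well-posedness, for any equation of state, when $(N-\frac32)(\sigma+1)>2$. Under explicit nondegeneracy conditions, we prove ill-posedness when $(N-\frac32)(\sigma+1)<2$. In particular, velocity in $H^{2+1/14}$ and vorticity in $H^{3/2+}$ suffice, and $1/14$ cannot be lowered, even for isentropic flows. Both results hold for the non-relativistic equations as well, and so the conjectured well-posedness in $H^{2+}\times H^{3/2+}$ is false. The Strichartz estimate behind the positive result comes from a Kirchhoff-type inequality on acoustic cones and a stopping-time decomposition of the fluid. The counterexample is a sound wave that steepens inside a thin waveguide made of vorticity or entropy.
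\end{abstract}

\tableofcontents

\section{Introduction}

We study the Cauchy problem for a perfect fluid in Minkowski space $(\R^{1+3},M)$, where $M=\operatorname{diag}(-1,1,1,1)$. The unknowns are the future-directed unit four-velocity $v$, the entropy per particle $s$, and the logarithm $h$ of the enthalpy per particle $H$. They satisfy
\begin{equation}\label{euler}
v^\beta\p_\beta h+c^2\p_\beta v^\beta=0,\qquad
v^\beta\p_\beta v_\alpha+\p_\alpha h+v_\alpha v^\beta\p_\beta h-\frac{\theta}{H}\p_\alpha s=0,\qquad
v^\beta\p_\beta s=0 .
\end{equation}
The pressure $p$, number density $n$, energy density $\varrho=nH-p$, temperature $\theta$ and sound speed $c$ are smooth functions of $(H,s)$, with $dH=dp/n+\theta\,ds$ and $c^2=\p p/\p\varrho|_s$. We work on an open set of $(H,s)$ on which $H>0$, $n>0$ and $0<c\le1$.

A solution has a wave-part, which travels along sound cones, and a transport-part, which travels with the fluid. The latter consists of the entropy gradient and the vorticity $\varpi^\alpha=-\epsilon^{\alpha\beta\gamma\delta}v_\beta\p_\gamma(Hv_\delta)$. Yu \cite{Yu} bounded the time of existence from below for data with $(h,v,\varpi)\in H^N$ and $s\in H^{N+1}$, $N>2$, assuming also that certain first derivatives of the transport-part are H\"older continuous. Our aim is to find how rough the transport-part may be, and what this costs in the wave-part.

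Put $V_\alpha:=Hv_\alpha$, $\vec V:=(V_1,V_2,V_3)$, and
\begin{equation}
\Psi:=(V_0,\vec V,s),\qquad \Xi:=(\curl\vec V,\nabla s).
\end{equation}
The array $\Psi$ ranges over an open set $\cO\subset\R^5$ and determines $(h,v,s)$. The array $\Xi$ is equivalent to $(\varpi,ds)$; see Remark \ref{R:equiv}. We fix a constant state $\bar\Psi\in\cO$ and set
\begin{equation}
\|\Psi\|_{N,\sigma,\alpha}:=\|\Psi-\bar\Psi\|_{H^N}+\|\Xi\|_{H^{\sigma-1}}+\|\Xi\|_{C^\alpha}.
\end{equation}
If $\sigma>5/2$ and $\alpha$ is small, the last term is controlled by the second. An \emph{$H^N$ solution} on $[0,T]$ is a solution with values in a compact subset of $\cO$ and with $\Psi-\bar\Psi\in C_tL^2\cap L^\infty_tH^N$.

\begin{theorem}[Main theorem]\label{T:main}
Let $2<N\le5/2$, $N\le\sigma\le N+1$, $0<\alpha<1$, and assume that
\begin{equation}\label{threshold}
\left(N-\tfrac32\right)(\sigma+1)>2 .
\end{equation}
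For every compact $\mathcal R\subset\cO$ and every $D>0$ there are $T,C,\delta>0$ with the following property. Each datum $\Psi_0$ with values in $\mathcal R$ and $\|\Psi_0\|_{N,\sigma,\alpha}\le D$ launches a solution of \eqref{euler} with $\Psi-\bar\Psi\in C([0,T];H^N)$ and
\begin{equation}\label{mainbound}
\sup_{0\le t\le T}\|\Psi(t)\|_{N,\sigma,\delta}+\|\p\Psi\|_{L^2([0,T];C^\delta)}\le C .
\end{equation}
It is the only $H^N$ solution with $\nabla\Psi\in L^1_tL^\infty_x$. It is smooth if $\Psi_0-\bar\Psi\in H^\infty$, and it depends continuously on such data in the $H^N$ topology.
\end{theorem}

Three cases show the range of the theorem.
\begin{enumerate}
\item Every $N>2$ is admissible with some $\sigma<3$, that is, with vorticity below $H^2$ and entropy below $H^3$.
\item With vorticity in $H^{3/2+}$ and entropy in $H^{5/2+}$, one may take $N=2+\frac1{14}$.
\item If $N>(1+\sqrt{57})/4\approx2.137$, one may take $\sigma=N$. Then H\"older continuity of the vorticity and entropy gradient is the only assumption besides $\Psi_0-\bar\Psi\in H^N$.
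\end{enumerate}
Our second result shows that the curve in \eqref{threshold} cannot be moved.

\begin{theorem}[Ill-posedness below the threshold]\label{T:ill}
Let $\bar\Psi$ be a state at rest at which $c<1$ and sound waves are genuinely nonlinear, that is,
\begin{equation}\label{gnl}
1-c^2+nHc\,\p c/\p p|_s\ne0 .
\end{equation}
Let $2<N\le\sigma$ and $(N-\frac32)(\sigma+1)<2$. Assume that
\[
\text{\emph{(a)} }\ \p c/\p s|_p\neq0\text{ at }\bar\Psi,\qquad\text{or}\qquad\text{\emph{(b)} }\ N<25/12 .
\]
Then the following statements hold for every $\epsilon>0$.
\begin{enumerate}
\item There is a smooth datum with $\|\Psi_0\|_{N,\sigma,\sigma-2}\le\epsilon$ which has no $H^N$ solution on $[0,\epsilon]$ satisfying $\sup_t\|\Psi(t)-\bar\Psi\|_{H^N}\le1/\epsilon$.
\item There is a datum with $\|\Psi_0\|_{N,\sigma,\sigma-2}\le\epsilon$ which has no $H^N$ solution on $[0,T]$ for any $T>0$.
\end{enumerate}
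In case \emph{(b)} the data have constant entropy.
\end{theorem}

Condition (b) is automatic when $\sigma\ge17/7$, and hence in the whole Sobolev range $\sigma>5/2$. We do not decide the critical case $(N-\frac32)(\sigma+1)=2$. Nor do we claim that the solutions in part 1 form shocks.

\subsection{Overview of Previous Low-Regularity Results}

The classical theory \cite{Majda} requires $N>5/2$. Irrotational isentropic flows obey quasilinear wave equations. For these, Strichartz estimates lowered the exponent in the works of Bahouri--Chemin \cite{BC}, Tataru \cite{Tataru} and Klainerman--Rodnianski \cite{KR}, until Smith--Tataru \cite{ST} reached $N>2$. Wang \cite{WangWave} gave a geometric proof of that result. Lindblad \cite{Lindblad} showed that $N=2$ fails for such equations, and An--Chen--Yin \cite{ACY} proved $H^2$ ill-posedness for the compressible Euler equations.

For non-relativistic flows with vorticity in $H^{2+}$, the range $N>2$ was obtained by Disconzi--Luo--Mazzone--Speck \cite{DLMS} under an extra H\"older assumption, and by Wang \cite{Wang} without it in the isentropic case. Andersson--Zhang \cite{AZ} treated $N>2$ with vorticity in $H^{2+}$ and entropy in $H^{3+}$, and $N>2$ with vorticity in $H^2$ and constant entropy. With vorticity in $H^{3/2+}$ and entropy in $H^{5/2+}$ they reached $N=5/2$. In the relativistic case, Yu's theorem \cite{Yu} rests on the formulation of Disconzi--Speck \cite{DS}. Zhang \cite{Zhang} then proved well-posedness for barotropic fluids with $N>2$ and $\varpi\in H^2$. Thus, as far as we know, all earlier results with $N<5/2$ require $\sigma\ge3$.

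For incompressible flow, the threshold for the vorticity is $H^{3/2}$ \cite{BL}. On this basis Wang \cite{Wang} conjectured that all $N>2$ and $\sigma>5/2$ are admissible. The same expectation is stated in \cite{AZ} and, for the relativistic equations, in \cite{Zhang}. Theorem \ref{T:ill} and its non-relativistic version in Section \ref{S:nonrel} disprove it, and Theorem \ref{T:main} gives the corrected statement.

\subsection{Main Ideas of the Proofs}

\paragraph{A local Strichartz estimate.} We prove an estimate for metrics $g$ such that $\p g$ is small in $L^2_tC^{0+}$ and $\Box g$ has small integrals along null geodesics (Theorem \ref{T:local}). These hypotheses control the null cones, through the decomposition of $\mathbf{Ric}(L,L)$ found by Klainerman--Rodnianski \cite{KR}. We then bound a wave by positive averages over cone sections. This is a crude form of the Kirchhoff--Sobolev parametrix (see \cite{KRK}), and it involves no derivatives of the connection coefficients. The averages are estimated by measuring intersections of spheres, in the spirit of Kolasa--Wolff \cite{KW} and of the overlap count in \cite{ST}. We do not use the Strichartz estimates of \cite{ST,WangWave,Yu}.

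\paragraph{The rough transport-part.} We split each dyadic piece of $\Psi$ into a wave-part and a transport-part, a frequency-localized variant of the splittings in \cite{Wang,Zhang}. A normal form, akin to Alinhac's good unknown \cite{Alinhac}, shows that the transport-part is essentially frozen into the fluid. As in \cite{BC,Tataru}, we truncate the metric and work on frequency-dependent time intervals. Here, however, the length of the intervals varies from one fluid particle to another. Few particles need very short intervals, and a sound wave passes each of them only once. A local energy estimate of Morawetz type turns this into the sharp loss.

\paragraph{The counterexample.} Harmonic waveguides were used by Smith--Sogge \cite{SS} and Smith--Tataru \cite{STc} to defeat linear Strichartz estimates. We build one from entropy or shear. To obtain a nonlinear effect, we modulate its strength periodically, so that the trapped wave follows Burgers' equation over many refocusing periods. The relative entropy method of Dafermos and DiPerna \cite{Dafermos} justifies the approximation.

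\subsection{Paper Outline}
Section \ref{S:eq} describes the structure of the equations, and Section \ref{S:boot} sets up the bootstrap argument. Section \ref{S:energy} contains the energy estimates. Section \ref{S:red} reduces Theorem \ref{T:main} to the local estimate, which is proved in Section \ref{S:geo}. Section \ref{S:ill} proves Theorem \ref{T:ill}, and Section \ref{S:nonrel} treats the non-relativistic equations.

\section{The Relativistic Euler Equations and Their Wave-Transport Structure}\label{S:eq}

\subsection{Notations}
Greek indices run from $0$ to $3$ and Latin indices from $1$ to $3$. We write $\nabla$ for spatial derivatives, $\p$ for space-time derivatives, and $\Ball_r:=\{|x|\le r\}$. The expression $\mathscr Q[f,f']$ denotes a bilinear form whose coefficients are smooth functions of $\Psi$. The material derivative, the inverse acoustical metric and the reduced wave operator are
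\begin{equation}
\B:=\p_t+B\cdot\nabla,\quad B^j:=\frac{v^j}{v^0},\qquad
g^{\alpha\beta}:=\frac{c^2M^{\alpha\beta}+(c^2-1)v^\alpha v^\beta}{c^2+(1-c^2)(v^0)^2},\qquad
\cL:=g^{\alpha\beta}\p_\alpha\p_\beta .
\end{equation}
The metric $g$ is Lorentzian and $g^{00}=-1$. For $\xi\ne0$ and $\zeta=(-B\cdot\xi,\xi)$ we have
\begin{equation}\label{G}
G(\Psi,\xi):=g^{\alpha\beta}\zeta_\alpha\zeta_\beta=\frac{c^2(|\xi|^2-(B\cdot\xi)^2)}{c^2+(1-c^2)(v^0)^2}>0 .
\end{equation}
Equivalently, $\B$ is $g$-timelike. A \emph{symbol of degree $m$} is a smooth matrix function on $\cO\times(\R^3\setminus\{0\})$ that is positively homogeneous of degree $m$ in $\xi$.

\subsection{The Wave-Transport Structure}
Since $\p_\alpha H=-v^\beta\p_\alpha V_\beta$, the first equation of \eqref{euler} is equivalent to $g^{\alpha\beta}\p_\alpha V_\beta=0$, and the second to $v^\beta(\p_\beta V_\alpha-\p_\alpha V_\beta)=\theta\p_\alpha s$. Hence \eqref{euler} is equivalent to
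\begin{equation}\label{Vsys}
\p_tV_i=\p_iV_0-B^j(\p_jV_i-\p_iV_j)+\frac{\theta}{v^0}\p_is,\qquad g^{\alpha\beta}\p_\alpha V_\beta=0,\qquad \B s=0 .
\end{equation}
Because $g^{00}=-1$, this system has the form $\p_t\Psi+A^j(\Psi)\p_j\Psi=0$. We write $A(\xi):=A^j\xi_j$, and we let $\mathsf d(\xi)$ be the Fourier symbol of the map $\Psi\mapsto\Xi$.

\begin{proposition}[Wave-transport structure]\label{P:struct}
There are a projection-valued symbol $\Pi$ of degree $0$, real and even in $\xi$, and symbols $\mathsf a,\mathsf r$ of degree $-1$ such that
\begin{equation}\label{Pi}
\Pi=\mathsf a\,\mathsf d,\qquad 1-\Pi=\mathsf r\,(A(\xi)-B\cdot\xi).
\end{equation}
Smooth solutions satisfy
\begin{align}
\cL\Psi&=C^{ij}(\Psi)\p_i\p_j\Psi+\mathscr Q[\nabla\Psi,\nabla\Psi],\qquad\text{where } C^{ij}\xi_i\xi_j=G\,\Pi,\label{wave}\\
\B\Xi&=\mathscr Q[\nabla\Psi,\Xi].\label{transport}
\end{align}
\end{proposition}

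\begin{proof}
Freeze the coefficients in \eqref{Vsys} and consider plane waves with frequency $\zeta=(\tau,\xi)$ and amplitude $(\hat V,\hat s)$. The equation $g^{\alpha\beta}\zeta_\alpha\zeta_\beta=0$ has two distinct real roots $\tau_\pm$, and for each of them $(\hat V,\hat s)=(\zeta,0)$ is a solution. These two eigenvectors span $\ker\mathsf d(\xi)$. The value $\tau=-B\cdot\xi$ differs from $\tau_\pm$ by \eqref{G}. For this value, \eqref{Vsys} imposes only the two conditions $\hat V_0+B^j\hat V_j+\theta\hat s/v^0=0$ and $g^{\alpha\beta}\zeta_\alpha\hat V_\beta=0$.

Thus $A(\xi)$ is diagonalizable, with simple eigenvalues $-\tau_\pm$ and the triple eigenvalue $B\cdot\xi$. Let $\Pi$ be the spectral projection of the latter. Let $\mathsf r$ invert $A(\xi)-B\cdot\xi$ on $\ker\Pi$ and vanish on the range of $\Pi$. Since $\mathsf d^*\mathsf d/|\xi|^2$ is a projection with kernel $\ker\mathsf d=\ker\Pi$, we may take $\mathsf a=\Pi\mathsf d^*/|\xi|^2$.

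Eliminating time derivatives from $\cL\Psi$ gives \eqref{wave} with $C^{ij}\xi_i\xi_j=-A(\xi)^2-2g^{0i}\xi_iA(\xi)+g^{ij}\xi_i\xi_j$. This matrix vanishes on $\ker\Pi$ and equals $G$ on the range of $\Pi$. Finally, let $\Omega=\curl\vec V$. The curl of the first equation in \eqref{Vsys} and the gradient of the third give
\[
\B\Omega=\Omega\cdot\nabla B-\Omega\operatorname{div}B+\nabla(\theta/v^0)\times\nabla s,\qquad \B\p_is=-\p_iB^j\,\p_js.\qedhere
\]
\end{proof}

\begin{remark}\label{R:equiv}
The two-form $dV$ is determined by $\varpi$ and by its contraction $\theta\,ds$ with $v$. By \eqref{Vsys}, $dV$ and $ds$ are also determined by $\Xi$. So $(\varpi,ds)$ and $\Xi$ are linear functions of each other, with coefficients smooth in $\Psi$. If $\Psi-\bar\Psi\in H^N$ and $\sigma-1\le N$, their norms in $H^{\sigma-1}$, and in $C^\alpha$ for $\alpha\le1/2$, are therefore equivalent. In particular, the data of \cite{Yu} are covered by the case $\sigma=N+1$.
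\end{remark}

\subsection{Facts from the Classical Theory}\label{S:classical}
The system is Friedrichs symmetrizable \cite[Chapter 1]{Chr}. We use the following standard consequences; see \cite{Majda,IT}. A datum in $\bar\Psi+H^\infty$ with values in a compact subset of $\cO$ has a unique smooth local solution. This solution continues as long as it stays in a compact subset of $\cO$ and $\nabla\Psi\in L^1_tL^\infty_x$. For solutions with values in a fixed compact set, and real $k\ge0$,
\begin{align}
\|\Psi(t)-\bar\Psi\|_{H^k}&\le C\exp\big(C\|\nabla\Psi\|_{L^1L^\infty}\big)\|\Psi(0)-\bar\Psi\|_{H^k},\label{Hk}\\
\|(\Psi-\Psi')(t)\|_{L^2}&\le C\exp\big(C\|\nabla\Psi\|_{L^1L^\infty}+C\|\nabla\Psi'\|_{L^1L^\infty}\big)\|(\Psi-\Psi')(0)\|_{L^2}.\label{diff}
\end{align}

\section{Norms, Littlewood--Paley Projections and Bootstrap Assumptions}\label{S:boot}

\subsection{Norms and Littlewood--Paley Projections}
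We write $\|\cdot\|_r$ for the $L^r(\R^3)$ norm, and $L^rL^{r'}$ for $L^r_tL^{r'}_x$. In Sections \ref{S:boot}--\ref{S:red}, the letters $\lambda,\mu,\nu$ denote dyadic numbers $\ge1$. The multiplier $P_{\le\nu}$ has a smooth radial symbol, equal to $1$ for $|\xi|\le\nu$ and to $0$ for $|\xi|\ge2\nu$. We put
\[
P_1:=P_{\le1},\quad P_\nu:=P_{\le\nu}-P_{\le\nu/2},\quad \tP_\nu:=\sum_{\nu/4\le\nu'\le4\nu}P_{\nu'},\qquad f_\nu:=P_\nu f,\quad f_{\le\nu}:=P_{\le\nu}f .
\]
When $\nu$ is fixed, $f^{lo}:=f_{\le\nu/16}$ and $f^{hi}:=f-f^{lo}$. By Fourier support,
\begin{equation}\label{lohi}
P_\nu f^{lo}=0,\qquad P_\nu(\phi f^{lo})=P_\nu(\tP_\nu\phi\cdot f^{lo}).
\end{equation}
The notation $c_\nu=c_\nu(t)$ stands for any sequence whose $\ell^2$ norm is bounded uniformly in $t$.

\subsection{Choice of Parameters}
Choose $\sigma_0\in(2,3)$ with $\sigma_0\le\sigma$ such that \eqref{threshold} holds for $\sigma_0$. Set
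\begin{equation}\label{param}
\kappa:=\frac{3-\sigma_0}{2(1+\sigma_0)},\qquad \delta:=\tfrac15\min\{\alpha,\kappa,N-2-\kappa\},\qquad q:=3/\delta .
\end{equation}
Condition \eqref{threshold} for $\sigma_0$ says exactly that $N>2+\kappa$. Hence $\delta>0$. Also $\kappa<1/6$ and $q>6$.

\subsection{Bootstrap Assumptions}
Fix a compact neighborhood $\mathcal R'\subset\cO$ of $\mathcal R$. In Sections \ref{S:energy} and \ref{S:red}, $\Psi$ is a smooth solution on $[0,T]$ with data as in Theorem \ref{T:main}, and we assume that
\begin{equation}\label{BA}
\Psi([0,T]\times\R^3)\subset\mathcal R',\qquad \int_0^Tb(t)^2\,dt\le1,\qquad\text{where } b(t):=1+\|\p\Psi(t)\|_{C^\delta}.
\end{equation}
Implicit constants may depend on $D$, $\mathcal R'$, the equation of state and the exponents. They do not depend on $T$ or on higher norms of $\Psi$.

Let $X(t,a)$ be the flow of $\B$, so that $\p_tX=B(t,X)$ and $X(0,a)=a$. By \eqref{BA}, the maps $X(t,\cdot)$ are uniformly bi-Lipschitz. We call $a$ the \emph{label} of the point $(t,X(t,a))$, and we regard functions of the label as functions on space-time.

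\section{Energy, H\"older and Local Energy Estimates}\label{S:energy}

\subsection{Basic Estimates}
By \eqref{Hk}, the equation and Sobolev embedding, and by Gr\"onwall's inequality for \eqref{transport} along the flow, we have uniformly in $t$
\begin{equation}\label{basic}
\|\Psi-\bar\Psi\|_{H^N}+\|\p\Psi\|_{H^{N-1}}+\|\p^2\Psi\|_2+\|\Psi\|_{C^{1/2}}+\|\Xi\|_{C^\delta}\lesssim1 .
\end{equation}
Moreover, $|\Psi(t,x)-\Psi(t',x)|\le|t-t'|^{1/2}$ by \eqref{BA}.

In particular, there is $\nu_0\lesssim1$ such that $\Psi_{\le\nu}$ takes values in a fixed compact subset of $\cO$ for $\nu\ge\nu_0/4$. For such $\nu$ and a symbol $\mathsf m$, define
\[
\mathsf m_\nu f(x):=\big[\mathsf m(\psi,-i\nabla)\tP_\nu f\big](x)\Big|_{\psi=\Psi_{\le\nu}(t,x)} .
\]
A \emph{$\nu$-multiplier} is the convolution with $\nu^3k(\nu\,\cdot)$ for a fixed Schwartz function $k$.

\begin{lemma}[Commutator estimates]
Let $\mathsf m$ have degree $m$, and let $K$ be either $\nu^{-m}\mathsf m_\nu$ or a $\nu$-multiplier. Let $\phi=\phi(\Psi)$ be a smooth scalar function and let $r\in\{2,\infty\}$. Then $\|Kf\|_r\lesssim\|f\|_r$, and
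\begin{gather}
\nu\|[K,\phi]f\|_r+\|[K,\phi]\nabla f\|_r+\|[K,\B]f\|_r\lesssim b\|f\|_r,\label{c1}\\
\|[P_\nu,\phi]\nabla\Psi\|_2\lesssim b\,c_\nu\nu^{-N},\qquad \|[P_\nu,\phi]\nabla\p\Psi\|_2\lesssim b\,\nu^{1-N}.\label{c2}
\end{gather}
For smooth matrix-valued $\phi$ and a multi-index $I$,
\begin{equation}\label{c3}
\big\|\mathsf m_\nu\big(\phi(\Psi)\nabla^If_\nu\big)-\big(\mathsf m\,\phi\,(i\xi)^I\big)_\nu f_\nu\big\|_r\lesssim b\,\nu^{m+|I|-1}\|f_\nu\|_r .
\end{equation}
\end{lemma}

\begin{proof}
We have $Kf(x)=\int k(x,y)f(x-y)\,dy$, where
\begin{equation}\label{kernel}
|k|+\nu^{-1}|\nabla_yk|+b^{-1}|\p_{t,x}k|\lesssim\nu^3\langle\nu y\rangle^{-6}.
\end{equation}
Estimate \eqref{c1} follows from $|\phi(x-y)-\phi(x)|\lesssim b|y|$, after an integration by parts in $y$ when $f$ is differentiated. Estimate \eqref{c3} follows from $|\Psi(x-y)-\Psi_{\le\nu}(x)|\lesssim b(|y|+\nu^{-1})$. By \eqref{lohi} and \eqref{c1},
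\[
\|[P_\nu,\phi]\nabla f\|_2\lesssim b\|f^{hi}\|_2+\|\tP_\nu\phi\|_2\|\nabla f^{lo}\|_\infty .
\]
Since $\phi(\Psi)-\phi(\bar\Psi)$ is bounded in $H^N$, the choices $f=\Psi$ and $f=\p\Psi$ give \eqref{c2}.
\end{proof}

\subsection{Estimates for the Wave-Part}
For $\nu\ge\nu_0$ we write $\Psi_\nu=W_\nu+Z_\nu$, where
\begin{equation}
W_\nu:=(1-\Pi)_\nu\Psi_\nu,\qquad Z_\nu:=\Pi_\nu\Psi_\nu=\mathsf a_\nu\Xi_\nu .
\end{equation}
We let $E_\nu$ denote any function with $\|E_\nu\|_\infty\lesssim b^2$ and $\|E_\nu\|_2\lesssim b^2\nu^{1-N}$.

\begin{lemma}[The wave-part]\label{L:wave}
We have $\|\cL\Psi_{\le\nu}\|_\infty\lesssim\nu b+b^2$, and
\begin{gather}
\|Z_\nu\|_\infty+\nu^{-1}\|\nabla Z_\nu\|_\infty\lesssim\nu^{-1-\delta},\label{Zbound}\\
\|\p W_\nu\|_\infty+\nu^{-1}\|\nabla\p W_\nu\|_\infty\lesssim\nu^{-\delta}b,\qquad\|\p W_\nu\|_2\lesssim\nu^{1-N},\label{Wbound}\\
\cL\Psi_\nu=-(G\mathsf a)_\nu\Xi_\nu+E_\nu,\qquad \cL W_\nu=E_\nu .\label{LW}
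\end{gather}
\end{lemma}

\begin{proof}
Estimates \eqref{Zbound} and \eqref{Wbound} follow from \eqref{basic}, the definition of $b$, and Bernstein's inequality $\|\nabla^j\p\Psi_{\le\nu}\|_\infty\lesssim\nu^{j+1}$.

Apply $P_{\le\nu}$ or $P_\nu$ to \eqref{wave}. Since $g^{00}$ is constant, all commutators have the form $[P,\phi]\nabla\p\Psi$. They are $O(b^2)$ in $L^\infty$ by \eqref{c1}, which proves the bound for $\cL\Psi_{\le\nu}$. Using also \eqref{c2} and $\|\mathscr Q[\nabla\Psi,\nabla\Psi]\|_{H^{N-1}}\lesssim b$, we obtain
\begin{equation}\label{LPsi}
\cL\Psi_\nu=C^{ij}(\Psi)\p_i\p_j\Psi_\nu+E_\nu .
\end{equation}
Replacing $C^{ij}(\Psi)$ by $C^{ij}(\Psi_{\le\nu})$ costs another $E_\nu$, and gives the first identity in \eqref{LW}.

In $\cL W_\nu$, the terms in which a derivative falls on $\Psi_{\le\nu}$ are bounded in $L^r$ by $b\|\p\Psi_\nu\|_r+(\nu b+b^2)\|\Psi_\nu\|_r$. They are of type $E_\nu$, because $\|\Psi_\nu\|_\infty\lesssim\min(1,b/\nu)$. By \eqref{c1}, \eqref{LPsi} and \eqref{c3},
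\[
\cL W_\nu=(1-\Pi)_\nu\cL\Psi_\nu+E_\nu=-\big((1-\Pi)G\Pi\big)_\nu\Psi_\nu+E_\nu=E_\nu.\qedhere
\]
\end{proof}

\subsection{Estimates for the Transport-Part}

\begin{proposition}[The transport-part is frozen into the fluid]\label{P:trans}
We have $\|\Xi(t)\|_{H^{\sigma-1}}\lesssim1$ on $[0,T]$. For each $\nu\ge\nu_0$ there is a function $z_\nu\ge0$ of the label alone such that
\begin{equation}\label{z}
\|z_\nu\|_2\lesssim\nu^{1-\sigma},\qquad z_\nu(a)\approx z_\nu(a')\quad\text{if }|a-a'|\le\nu^{-1},
\end{equation}
and such that, for every symbol $\mathsf m$ of degree $m$,
\begin{equation}\label{zpoint}
|\mathsf m_\nu\Xi_\nu|\lesssim\nu^m(z_\nu+\nu^{-1}b)\qquad\text{on }[0,T]\times\R^3 .
\end{equation}
\end{proposition}

\begin{proof}
Let $Y(t):=1+\|\Xi(t)\|_{H^{\sigma-1}}$. Call $f$ \emph{removable} at frequency $\nu$ if $f=\B y+e$, where
\[
\|y\|_2\lesssim c_\nu\nu^{-N},\qquad\|y\|_\infty\lesssim b\nu^{-1},\qquad\|e\|_2\lesssim bYc_\nu\nu^{1-\sigma}.
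\]
Since $\sigma-1\le N$, terms of size $bc_\nu\nu^{-N}$ in $L^2$ may be included in $e$. By \eqref{c1}, $\nu$-multipliers therefore preserve removability. So does multiplication by any $\phi$ with $\|\phi\|_\infty\lesssim1$ and $\|\B\phi\|_\infty\lesssim b$. Smooth functions of $\Psi$ have these two properties. So do $\Xi^{lo}$ and $\nu^{-1}\nabla\Xi^{lo}$, by \eqref{transport}, \eqref{basic} and \eqref{c1}.

\emph{Step 1: $\nabla\Psi_\nu$ is removable.} In this step, errors are measured in $L^2$. By \eqref{c2}, $\B\Psi_\nu=-(A^j-B^j)\p_j\Psi_\nu+O(bc_\nu\nu^{-N})$. Let $y:=-(\xi_k\mathsf r)_\nu\Psi_\nu$. By \eqref{c1}, \eqref{c3} and \eqref{Pi},
\[
\B y=\big(i\xi_k(1-\Pi)\big)_\nu\Psi_\nu+O(bc_\nu\nu^{-N})=\p_k\Psi_\nu-(i\xi_k\mathsf a)_\nu\Xi_\nu+O(bc_\nu\nu^{-N}).
\]
This proves the claim. By \eqref{c2}, it follows that $\tP_\nu(\phi(\Psi)\nabla\Psi)$ is removable for each smooth $\phi$. Hence so is $\nu\tP_\nu B=\nu\Delta^{-1}\operatorname{div}\tP_\nu\nabla B$.

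\emph{Step 2: $\B\Xi_\nu$ is removable.} By \eqref{transport},
\[
\B\Xi_\nu=-[P_\nu,B]\cdot\nabla\Xi+P_\nu\mathscr Q[\nabla\Psi,\Xi].
\]
By \eqref{c1}, the contribution of $\Xi^{hi}$ has $L^2$ norm $\lesssim b\|\Xi^{hi}\|_2\lesssim bYc_\nu\nu^{1-\sigma}$. By \eqref{lohi}, the contribution of $\Xi^{lo}$ is a sum of terms of the forms
\[
P_\nu\big(\nu\tP_\nu B\cdot\nu^{-1}\nabla\Xi^{lo}\big),\qquad P_\nu\big(\tP_\nu(\phi(\Psi)\nabla\Psi)\,\Xi^{lo}\big).
\]
These are removable by Step 1.

\emph{Step 3: Conclusion.} We now have $\B(\Xi_\nu-y_\nu)=e_\nu$, with $y_\nu$ and $e_\nu$ as above. Integrate along the flow, multiply by $\nu^{\sigma-1}$, and take the $\ell^2L^2$ norm. Frequencies below $\nu_0$ are controlled by \eqref{basic}. We get $Y(t)\lesssim1+\int_0^tbY$, and so $Y\lesssim1$.

Next let $\Xi^*_\nu(a):=\sup_t|(\Xi_\nu-y_\nu)(t,X(t,a))|$. Minkowski's inequality gives
\[
\|\Xi^*_\nu\|_2\lesssim\|(\Xi_\nu-y_\nu)(0)\|_2+\|e_\nu\|_{L^1L^2}\lesssim\nu^{1-\sigma}.
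\]
The function $z_\nu:=\nu^3\langle\nu\,\cdot\rangle^{-6}*\Xi_\nu^*$ satisfies \eqref{z}. Estimate \eqref{zpoint} follows from $|\Xi_\nu|\lesssim\Xi_\nu^*+b\nu^{-1}$, from \eqref{kernel}, and from the bi-Lipschitz property of $X$.
\end{proof}

\subsection{Local Energy Estimates along Flow Lines}
We say that a smooth function $u$ has \emph{frequency $\lambda$} if its spatial Fourier transform is supported in $\lambda/8\le|\xi|\le8\lambda$. For such $u$, put
\[
\|u\|_{\cE}:=\|\p u\|_{L^\infty L^2}+\|\cL u\|_{L^1L^2},\qquad |u|_*:=\lambda|u|+|\p u|+\lambda^{-1}|\nabla\p u| .
\]
By \eqref{c1}, $\lambda$-multipliers are bounded for the norm $\|\cdot\|_\cE$.

\begin{lemma}[Local energy estimate]\label{L:LE}
Let $u$ have frequency $\lambda$. For all $a\in\R^3$, $\rho\ge\lambda^{-1}$ and $\nu_0\le\nu\le\lambda$,
\begin{align}
\int_0^T\!\!\int_{|x-X(t,a)|\le\rho}|u|_*^2\,dx\,dt&\lesssim\rho\,\|u\|_\cE^2,\label{LE}\\
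\big\|z_\nu|u|_*\big\|_{L^2L^2}&\lesssim\nu^{2-\sigma}\|u\|_\cE.\label{bilinear}
\end{align}
\end{lemma}

\begin{proof}
Each term of $|u|_*$ is bounded by a sum of terms $|\p Ku|$ with $\lambda$-multipliers $K$. So it suffices to prove \eqref{LE} for $|\p u|$, with $u$ real. Let $\epsilon_1$ be a small constant. We may assume that $\rho\le\epsilon_1/2$. After a finite angular decomposition and a rotation, we may also assume that $|\xi'|\le\epsilon_1|\xi_1|$ on the Fourier support of $u$, where $\xi'=(\xi_2,\xi_3)$.

The current $J^\alpha:=g^{\alpha\beta}\p_\beta u\,\p_1u-\frac12\delta^\alpha_1g^{-1}(du,du)$ satisfies $\p_\alpha J^\alpha=\cL u\,\p_1u+O(b|\p u|^2)$. Let $y:=x-X(t,a)$, and let $\chi(y)$ be a cutoff to $|y|\le\epsilon_1$ that equals $1$ for $|y|\le\epsilon_1/2$. Integrating the identity against $\chi^2\arctan(y_1/\rho)$ gives
\begin{equation}\label{LE1}
\Big|\iint\chi^2m\,\big(J^1-\p_tX^1J^0\big)\,dx\,dt\Big|\le C(\epsilon_1)\|u\|_\cE^2,\qquad m:=\frac{\rho}{\rho^2+y_1^2}.
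\end{equation}
Write $du=(\B u)\,dt+\p_1u\,(dx^1-B^1dt)+O(|\nabla'u|)$, where $\nabla'=(\p_2,\p_3)$. Then
\[
J^1-B^1J^0=\tfrac12(\B u)^2+\tfrac12G(\Psi,e_1)(\p_1u)^2+O(|\nabla'u||\p u|).
\]
On the support of $\chi$ we have $|\p_tX-B|\lesssim\epsilon_1^{1/2}$. Hence $J^1-\p_tX^1J^0\ge C^{-1}|\p u|^2-C|\nabla'u|^2$ there, with $C$ independent of $\epsilon_1$.

Now $\nabla'u=k*\p_1u$, where $|k(y)|\lesssim\epsilon_1\cdot\epsilon_1^2\lambda^3\langle\lambda y_1\rangle^{-6}\langle\epsilon_1\lambda y'\rangle^{-6}$. The weight $m$ depends only on $y_1$, and it varies slowly at the scale $\lambda^{-1}\le\rho$. Therefore
\[
\|\chi m^{1/2}\nabla'u\|_2\le C\epsilon_1\|\chi m^{1/2}\p_1u\|_2+C(\epsilon_1)\lambda^{-1}\rho^{-1/2}\|\p_1u\|_2,
\]
where the last term comes from commuting with $\chi$. For small $\epsilon_1$, the $\nabla'u$ term in \eqref{LE1} can thus be absorbed. This proves \eqref{LE}.

For \eqref{bilinear}, cut the label space into cubes $Q$ of side $\nu^{-1}$. By \eqref{LE} and \eqref{z}, the square of the left side is $\lesssim\sum_Q\sup_Qz_\nu^2\,\nu^{-1}\|u\|_\cE^2\lesssim\nu^2\|z_\nu\|_2^2\|u\|^2_\cE$.
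\end{proof}

\section{Reduction of the Strichartz Estimates to a Rescaled Local Estimate}\label{S:red}

\begin{theorem}[Frequency-localized Strichartz estimate]\label{T:Str}
Under \eqref{BA}, there is $\lambda_0\lesssim1$ such that every $u$ of frequency $\lambda\ge\lambda_0$ satisfies
\[
\|u\|_{L^2L^\infty}\lesssim\lambda^{\kappa+2\delta}\|u\|_\cE .
\]
\end{theorem}

\subsection{Proof of Theorem \ref{T:main} Using Theorem \ref{T:Str}}
We have $\Psi_\lambda=\tP_\lambda W_\lambda+\tP_\lambda Z_\lambda$. By Lemma \ref{L:wave} and \eqref{c1}, $\|\tP_\lambda W_\lambda\|_\cE\lesssim\lambda^{1-N}$. Theorem \ref{T:Str} and \eqref{param} then give $\lambda^{1+\delta}\|\tP_\lambda W_\lambda\|_{L^2L^\infty}\lesssim\lambda^{-\delta}$. For any $\lambda_1\ge\lambda_0$, the equation, \eqref{basic} and \eqref{Zbound} imply
\[
b\lesssim1+\sup_\lambda\lambda^\delta\|\nabla\Psi_\lambda\|_\infty\lesssim\lambda_1+\sum_{\lambda>\lambda_1}\lambda^{1+\delta}\|\tP_\lambda W_\lambda\|_\infty .
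\]
Hence $\|b\|_{L^2}\lesssim\lambda_1T^{1/2}+\lambda_1^{-\delta}$. Choose $\lambda_1$ large and then $T$ small, so that $\|b\|_{L^2}\le1/2$. Since $|\Psi(t)-\Psi(0)|\le T^{1/2}$, both assumptions in \eqref{BA} are strictly improved. By continuity and Section \ref{S:classical}, smooth solutions exist on a uniform interval $[0,T]$. They satisfy \eqref{mainbound} by \eqref{basic} and Proposition \ref{P:trans}.

For general data we use the usual frequency envelope argument \cite{IT}. For large $\nu$, the data $P_{\le\nu}\Psi_0$ satisfy the hypotheses uniformly, with $\mathcal R$ and $D$ enlarged. Let $\Psi^{(\nu)}$ be the corresponding solutions, and let $d_\nu\in\ell^2$ be a slowly varying majorant of $\nu^N\|P_\nu(\Psi_0-\bar\Psi)\|_2$. By \eqref{Hk} and \eqref{diff},
\[
\|\Psi^{(\nu)}-\bar\Psi\|_{L^\infty H^{N+1}}\lesssim\nu d_\nu,\qquad\|\Psi^{(2\nu)}-\Psi^{(\nu)}\|_{L^\infty L^2}\lesssim\nu^{-N}d_\nu .
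\]
So $\Psi^{(\nu)}$ converges in $C_tH^N$ to a solution $\Psi$, with error $\lesssim(\sum_{\nu'\ge\nu}d_{\nu'}^2)^{1/2}$, and \eqref{mainbound} passes to the limit. The convergence is uniform over $H^N$-compact sets of data. Together with \eqref{diff}, this gives continuous dependence. Uniqueness follows from \eqref{diff}. \qed

\subsection{The Local Estimate}
We deduce Theorem \ref{T:Str} from the following statement, which does not involve the fluid.

\begin{theorem}[Local Strichartz estimate]\label{T:local}
Let $6<q<\infty$ and $0<\varsigma<1$. There are $\eta,C>0$ with the following property. Let $g$ be a smooth Lorentzian metric on $\mathcal Q:=[0,1]\times\Ball_{10}$ with $g^{00}=-1$. Put $\cL:=g^{\alpha\beta}\p_\alpha\p_\beta$ and $F_{\alpha\beta}:=\cL g_{\alpha\beta}$. Assume that
\begin{equation}\label{H1}
\|g-M\|_{L^\infty}+\|\p g\|_{L^2C^\varsigma}\le\eta .
\end{equation}
Assume also that any two null geodesics $(t,\gamma(t))$ and $(t,\gamma'(t))$ in $\mathcal Q$, defined on a common interval $I$, satisfy
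\begin{equation}\label{H2}
\int_I|F(t,\gamma)|\,dt\le\eta,\qquad\int_I|F(t,\gamma)-F(t,\gamma')|\,dt\le\eta\sup_I|\gamma-\gamma'|^\varsigma .
\end{equation}
Then every smooth $u$ satisfies
\[
\|u\|_{L^2L^q([0,1]\times\Ball_1)}\le C\big(\|u\|_{L^2(\mathcal Q)}+\|\p u\|_{L^2(\mathcal Q)}+\|\cL u\|_{L^1L^2(\mathcal Q)}\big).
\]
\end{theorem}

In the rest of this section, $\lambda$ is large and $u$ has frequency $\lambda$. If $T\le\lambda^{-1}$, Theorem \ref{T:Str} follows from Bernstein's inequality, so we assume that $T>\lambda^{-1}$. A \emph{scale} is a number $\ell=2^{-j}T$, $j\ge0$, with $\lambda^{-1}\le\ell\le\lambda^{-2\kappa}$. The largest scale $\ell_0$ satisfies $T/\ell_0\le2\lambda^{2\kappa}$.

\subsection{The Truncated Metric}
Given a scale $\ell$, let $\mu$ be the smallest dyadic number with $\mu\ge(\lambda/\ell)^{1/2}$. Then $\ell^{-1}\le\mu\le\lambda$. We truncate the wave-part at frequency $\lambda$ and the transport-part at frequency $\mu$:
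\[
\widetilde\Psi:=\Psi_{\le\mu}+\sum_{\mu<\nu\le\lambda}W_\nu=\Psi_{\le\lambda}-\sum_{\mu<\nu\le\lambda}Z_\nu,\qquad\tilde g:=g(\widetilde\Psi),\qquad\widetilde\cL:=\tilde g^{\alpha\beta}\p_\alpha\p_\beta .
\]
By \eqref{basic}, \eqref{Zbound} and \eqref{Wbound}, for $\varsigma<\delta$ we have
\begin{equation}\label{tg}
\|\Psi-\widetilde\Psi\|_\infty\lesssim\lambda^{-1/2},\qquad\|\p\tilde g\|_{C^\varsigma}\lesssim b,\qquad\|\nabla\p\widetilde\Psi\|_\infty\lesssim\lambda b .
\end{equation}
By \eqref{zpoint} and $\mu^2\ge\lambda$, we also have the finer bound
\begin{equation}
\lambda|g-\tilde g|\lesssim b+\mathcal Z,\qquad\text{where }\mathcal Z:=\lambda\sum_{\mu<\nu\le\lambda}\nu^{-1}z_\nu .
\end{equation}
The operator $\cL-\widetilde\cL$ does not contain $\p_t^2$. Hence Lemma \ref{L:wave} and \eqref{zpoint} give
\begin{align}
|\widetilde\cL u|&\lesssim|\cL u|+(b+\mathcal Z)|u|_*,\label{tLu}\\
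|\widetilde\cL\tilde g|&\lesssim\ell^{-1}b+b^2\log\lambda+\sum_{\ell^{-1}<\nu\le\mu}\nu z_\nu+b\,\mathcal Z.\label{tLg}
\end{align}
Finally, \eqref{basic} and Bernstein's inequality give the crude bound $\|\nabla\widetilde\cL\tilde g\|_\infty\le\lambda^{C_1}$, for an absolute constant $C_1$. We fix $\varsigma:=\delta/(2C_1+2)$.

\subsection{Good Cubes}
Let $Q$ be a cube of side $\ell$ in label space. Let $\mathcal T_Q$ be the set of points of $[0,T]\times\R^3$ with label in $Q$. Let $\mathcal T_Q^*$ be the set of those with label in the concentric cube $C_0Q$, where $C_0$ is a large constant fixed in the next proof. We call $Q$ \emph{good} if
\begin{equation}\label{good}
\mathfrak m(Q):=\ell^{3/2}\sum_{\ell^{-1}<\nu\le\lambda}\min(\nu,\mu)^2\|z_\nu\|_{L^2(3C_0Q)}\le\lambda^{-\delta},
\end{equation}
and \emph{bad} otherwise.

\begin{lemma}[The estimate on a good cube]\label{L:good}
Let $Q$ be good, and let $I\subset[0,T]$ be an interval of length $\ell$. With all time integrals taken over $I$,
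\begin{equation}\label{cell}
\|u\|^2_{L^2L^q(\mathcal T_Q)}\lesssim\ell^{-1}\big\||u|_*\big\|^2_{L^2L^2(\mathcal T^*_Q)}+\ell\,\big\|\mathcal Z|u|_*\big\|^2_{L^2L^2(\mathcal T^*_Q)}+\big\||\cL u|+b|u|_*\big\|^2_{L^1L^2(\mathcal T^*_Q)} .
\end{equation}
\end{lemma}

\begin{proof}
Let $I=[t_I,t_I+\ell]$. For each $x_*$ there is an affine map
\[
(t,x)\mapsto\big(t_I+\ell t,\ x_*+\ell(\Lambda x+t\mathsf w)\big),
\]
with $\Lambda$, $\Lambda^{-1}$ and $\mathsf w$ bounded, which pulls $\tilde g(t_I,x_*)$ back to $\ell^2M$. Boundedly many such images of $[0,1]\times\Ball_1$ cover the part of $\mathcal T_Q$ over $I$. For $C_0$ large, the corresponding images of $\mathcal Q$ lie in $\mathcal T_Q^*$. We check the hypotheses of Theorem \ref{T:local} for the pullback of $\ell^{-2}\tilde g$.

By \eqref{tg} and the H\"older continuity of $\Psi$, the left side of \eqref{H1} is $O(\ell^{1/2})$. Next, let $\gamma$ be a $\tilde g$-null geodesic in the part of $\mathcal T^*_Q$ over $I$. Its velocity varies by $O(\ell^{1/2})$, and so does $B$ on the set of points over $I$ with label in $3C_0Q$. Also $|\dot\gamma-B|\gtrsim1$, because $\B$ is timelike. So for each $a\in3C_0Q$, the label of $\gamma(t)$ stays within $\nu^{-1}$ of $a$ for a total time $O(\nu^{-1})$. For $\nu>\ell^{-1}$, \eqref{z} and Fubini's theorem now give
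\[
\int_\gamma z_\nu^2\,dt\lesssim\nu^3\cdot\nu^{-1}\|z_\nu\|^2_{L^2(3C_0Q)} .
\]
Insert this in \eqref{tLg}, and use the Cauchy--Schwarz inequality and $\ell\lambda\le\ell^2\mu^2$. We obtain
\[
\ell\int_\gamma|\widetilde\cL\tilde g|\,dt\lesssim\ell^{1/2}+\ell\log\lambda+\mathfrak m(Q)\lesssim\lambda^{-\delta}.
\]
The left side is comparable to the first integral in \eqref{H2} after rescaling. With $d:=\sup|\gamma-\gamma'|$, the second integral in \eqref{H2} is $\lesssim\min(\lambda^{-\delta},\lambda^{C_1}d)\le\lambda^{-\delta/2}d^\varsigma$.

So Theorem \ref{T:local} applies for large $\lambda$. After scaling back and dropping a factor $\ell^{3/q}$, it gives
\[
\|u\|_{L^2L^q(\mathcal T_Q)}\lesssim\ell^{-1/2}\big\|\ell^{-1}|u|+|\p u|\big\|_{L^2L^2(\mathcal T_Q^*)}+\|\widetilde\cL u\|_{L^1L^2(\mathcal T_Q^*)} .
\]
We conclude by \eqref{tLu} and $\ell^{-1}\le\lambda$.
\end{proof}

\subsection{Proof of Theorem \ref{T:Str} Using Theorem \ref{T:local}}
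Consider the nested grids of cubes whose sides are the scales. By Minkowski's inequality and \eqref{z}, the cubes of side $\ell$ satisfy
\[
\sum_Q\mathfrak m(Q)^2\lesssim\ell^3\Big(\sum_\nu\min(\nu,\mu)^2\nu^{1-\sigma_0}\Big)^2\lesssim\ell^3\mu^{6-2\sigma_0}\approx\ell^{\sigma_0}\lambda^{3-\sigma_0}=:\mathcal N_\ell .
\]
Thus there are $O(\lambda^{2\delta}\mathcal N_\ell)$ bad cubes of side $\ell$. Since $\sigma_0>2$, there are none at the smallest scale. The definition of $\kappa$ gives
\begin{equation}\label{Nsum}
\sum_\ell\mathcal N_\ell\lesssim\lambda^{-2\kappa\sigma_0+3-\sigma_0}=\lambda^{2\kappa}.
\end{equation}

The maximal good cubes partition the label space. Each of them either has side $\ell_0$ or has a bad parent. Since $q\ge2$, the quantity $\|u\|^2_{L^2L^q}$ is at most the sum of the left sides of \eqref{cell}, over the maximal good cubes $Q$ and over the $T/\ell$ intervals $I$ of length $\ell$ that partition $[0,T]$. For fixed $\ell$, the sets $\mathcal T^*_Q$ have bounded overlap. We normalize $\|u\|_\cE=1$ and sum the three terms on the right of \eqref{cell}.

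For the first term, the cubes of side $\ell_0$ contribute $\lesssim T/\ell_0\lesssim\lambda^{2\kappa}$ in total. By \eqref{LE}, each smaller cube contributes $O(1)$ after summation over $I$. The number of smaller cubes is $O(\lambda^{2\kappa+2\delta})$ by \eqref{Nsum}.

For the second term, \eqref{bilinear} gives $\|\mathcal Z|u|_*\|_{L^2L^2}\lesssim\lambda\mu^{1-\sigma_0}$. So the scale $\ell$ contributes $\lesssim\ell\lambda^2\mu^{2-2\sigma_0}\approx\mathcal N_\ell$, and \eqref{Nsum} applies again.

For the third term, each of the $O(\log\lambda)$ scales contributes $O(1)$, by Minkowski's inequality.

Therefore $\|u\|_{L^2L^q}\lesssim\lambda^{\kappa+\delta}$. Bernstein's inequality costs a further factor $\lambda^{3/q}=\lambda^\delta$. \qed

\section{Control of the Acoustic Geometry and Proof of the Local Estimate}\label{S:geo}

In this section $g$ is as in Theorem \ref{T:local}, $\eta$ is small, and constants depend only on $q$ and $\varsigma$. Put
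\[
b_0(t):=\|\p g(t)\|_{C^\varsigma},\qquad\mathfrak e:=\eta+\mathcal Mb_0,
\]
where $\mathcal M$ is the uncentered Hardy--Littlewood maximal operator on $[0,1]$. Then $b_0\le\mathfrak e$ and $\|\mathfrak e\|_{L^2}\lesssim\eta$. It is important that $\mathfrak e$ does not depend on the choice of a cone.

\subsection{Geometric Quantities}
Let $\bp=(t_0,x_0)\in[0,1]\times\Ball_5$. Choose affine coordinates $(t,\Lambda(x-x_0)+(t-t_0)\mathsf w)$, with $|\Lambda-\mathrm{id}|+|\mathsf w|\lesssim\eta$, in which $g(\bp)=M$. For $\omega\in\Sph$, consider the null geodesic through $\bp$ whose velocity at $\bp$ is $\omega$ in these coordinates. Let $\gamma(t;\bp,\omega)$ be its position at time $t\in[0,1]$, and put $S_t(\bp):=\gamma(t;\bp,\Sph)$ and $L:=(1,\dot\gamma)$.

Let $\mathbf D$ be the Levi-Civita connection of $g$. Then $\mathbf D_LL=kL$, with $k=\Gamma^0_{\alpha\beta}L^\alpha L^\beta$. Let $\bn$ be the Euclidean unit vector in the direction of $(g_{i\alpha}L^\alpha)_{i=1,2,3}$. We use Gauss's lemma in the following form: for a variation through null geodesics, the scalar product of the variation field with the affinely parametrized tangent is constant along the geodesic. In particular, $\bn\cdot\p_\omega\gamma=0$.

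We write $\gs$ for the metric induced on $S_t(\bp)$, and $\chi(Y,Y'):=g(\mathbf D_YL,Y')$ for its null second fundamental form.

\begin{proposition}[Control of the cones]\label{P:cones}
For $t\ne t_0$, the set $S_t(\bp)$ is an embedded sphere, and
\begin{gather}
|\dot\gamma-\omega|+|\bn-\omega|\lesssim\eta,\qquad\p_\omega\gamma=(t-t_0)\big(\mathrm{id}+O(\eta)\big),\label{cone1}\\
\big|\chi-(t-t_0)^{-1}\gs\big|\lesssim\mathfrak e(t).\label{cone2}
\end{gather}
In particular,
\begin{equation}\label{bilip}
\gamma(t;\bp,\omega)-\gamma(t;\bp,\omega')=(t-t_0)\big(\omega-\omega'+O(\eta|\omega-\omega'|)\big).
\end{equation}
\end{proposition}

\begin{proof}
We work in the affine coordinates above. By time reflection we may assume that $r:=t-t_0>0$. We write $\|\cdot\|_\varsigma$ for the $C^\varsigma$ norm in $\omega$ at fixed $t$, and we set
\[
\chi':=\chi-r^{-1}\gs,\qquad\beta(t):=\int_{t_0}^tb_0\le\min\big(\eta,\ r\,\mathfrak e(t)\big).
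\]
We argue by continuity, assuming on an interval $(t_0,t_*]$ that
\begin{equation}\label{BAgeo}
|r^{-1}\p_\omega\gamma-\mathrm{id}|\le\eta^{1/2},\qquad\int_{t_0}^{t_*}\|\chi'\|^2_\varsigma\,dt\le\eta .
\end{equation}
This holds for $t_*$ close to $t_0$: since $g$ is smooth, $\gamma/r$ is smooth up to $r=0$ and $\|\chi'\|_\varsigma$ is bounded there.

\emph{Step 1: First-order quantities.} By \eqref{BAgeo}, $\gamma$ is Lipschitz in $\omega$, so $\|\p g\circ\gamma\|_\varsigma\lesssim b_0$. Also $L$ is bounded, because it is null and $L^0=1$. Integrating the geodesic equation gives
\[
\|L-(1,\omega)\|_\varsigma+\|g\circ\gamma-M\|_\varsigma+\|r^{-1}\gamma-\omega\|_\varsigma+\|\bn-\omega\|_\varsigma\lesssim\beta .
\]
The map $\omega\mapsto\hat x:=\gamma/|\gamma|$ is $C^1$-close to the identity, so it is a bi-Lipschitz diffeomorphism of $\Sph$. Hence $S_t(\bp)=\{re^{f(\hat x)}\hat x:\hat x\in\Sph\}$ for a smooth function $f$. Its gradient on $\Sph$ is $\hat x-\bn/(\bn\cdot\hat x)$, and therefore $\|f\|_{C^{1,\varsigma}}\lesssim\beta$.

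\emph{Step 2: The trace of $\chi'$ controls $\chi'$.} Up to $O(b_0)$ in $C^\varsigma$, the tensor $\chi$ is the second fundamental form of $S_t(\bp)$ in the time slice. We compute the latter from the defining function $\log|x|-f(x/|x|)$. In frames lifted from $\Sph$, Step 1 gives
\[
\big\|r\chi'+\nabla^2_{\Sph}f\big\|_\varsigma+\big\|r\tr\chi'+\Delta_{\Sph}f\big\|_\varsigma\lesssim\beta+rb_0+\beta\|f\|_{C^{2,\varsigma}} .
\]
We use the Schauder estimate $\|f\|_{C^{2,\varsigma}}\lesssim\|\Delta_{\Sph}f\|_\varsigma+\|f\|_\infty$ and absorb the last term. This yields
\begin{equation}\label{schauder}
\|\chi'\|_\varsigma\lesssim\|\tr\chi'\|_\varsigma+\mathfrak e .
\end{equation}

\emph{Step 3: The Raychaudhuri equation.} The equation $L\tr\chi=-|\chi|^2+k\tr\chi-\mathbf{Ric}(L,L)$ can be written as
\[
L\tr\chi'+\frac2r\tr\chi'=\frac2rk+k\tr\chi'-|\chi'|^2-\mathbf{Ric}(L,L).
\]
Let $\Gamma_\alpha:=g_{\alpha\beta}g^{\gamma\delta}\Gamma^\beta_{\gamma\delta}$. In coordinates,
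\[
\mathbf{Ric}_{\alpha\beta}=-\tfrac12F_{\alpha\beta}+\tfrac12(\p_\alpha\Gamma_\beta+\p_\beta\Gamma_\alpha)+(\text{terms quadratic in }\p g).
\]
Following \cite{KR}, set $\Gamma_L:=\Gamma_\alpha L^\alpha$ and $y:=\tr\chi'+\Gamma_L$. Then
\[
r^{-2}L(r^2y)=\frac2r(k+\Gamma_L)+\tfrac12F_{\alpha\beta}L^\alpha L^\beta+E,\qquad\|E\|_\varsigma\lesssim\|\chi'\|_\varsigma^2+b_0^2 .
\]
Integrate from the vertex, where $r^2y\to0$. The three terms on the right contribute to $\|y\|_\varsigma$ at most $O(\beta/r)$, $O(\eta)$ and $O(\eta)$ respectively; here we use Step 1, \eqref{H2} and \eqref{BAgeo}. Thus $\|y\|_\varsigma\lesssim\mathfrak e$, and \eqref{schauder} gives $\|\chi'\|_\varsigma\lesssim\mathfrak e$. This proves \eqref{cone2}, and it improves the second bound in \eqref{BAgeo} to $O(\eta^2)$.

\emph{Step 4: Jacobi fields.} Let $J$ be a derivative of $\gamma$ in $\omega$. The vector $\mathbf D_JL$ is orthogonal to $L$, so it is the sum of $\chi(J)$ and a multiple of $L$. Its time component is $O(b_0|J|)$. Hence $\p_t(J/r)=O(\mathfrak e|J|/r)$. Gr\"onwall's inequality gives the second statement in \eqref{cone1}, which improves the first bound in \eqref{BAgeo}.
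\end{proof}

\subsection{A Kirchhoff-Type Inequality}
For $\bp=(t,x)$ and $\tau<t$, define
\[
\mathcal A_\tau f(\bp):=(t-\tau)\int_{\Sph}f\big(\gamma(\tau;\bp,\omega)\big)\,d\omega .
\]
A space-time function $f$ is evaluated here at time $\tau$. For $f\ge0$, \eqref{cone1} shows that $\mathcal A_\tau f(\bp)\approx(t-\tau)^{-1}\int_{S_\tau(\bp)}f$. We also put $\mathcal A'_\tau u:=\mathcal A_\tau|\p u|+(t-\tau)^{-1}\mathcal A_\tau|u|$.

\begin{lemma}[Kirchhoff-type inequality]\label{L:K}
For $\bp=(t,x)\in[0,1]\times\Ball_1$ and $0\le\tau_0<t$,
\[
|u(\bp)|\lesssim\mathcal A'_{\tau_0}u(\bp)+\int_{\tau_0}^t\Big(\mathcal A_\tau|\cL u|(\bp)+\mathfrak e(\tau)\,\mathcal A'_\tau u(\bp)\Big)\,d\tau .
\]
\end{lemma}

\begin{proof}
Let $r:=t-\tau$, and let $\mathbf T$ be the future unit normal of the time slices. On the backward cone of $\bp$ we have $L=\mathbf T-\mathbf N$, where $\mathbf N$ is the outward unit normal of $S_\tau=S_\tau(\bp)$ in the slice. Put $\underline L:=\mathbf T+\mathbf N=2\mathbf T-L$, so that $\mathbf D_L\underline L=O(b_0)$. By \eqref{cone2}, $\tr\chi=-2/r+O(\mathfrak e)$, and the mean curvature of $S_\tau$ in the slice is $2/r+O(\mathfrak e)$. Expanding the wave operator in the null frame gives
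\[
\cL u=-L\underline Lu+\Delta_{\gs}u+r^{-1}(\underline Lu-Lu)+O(\mathfrak e|\p u|).
\]
Recall that $\frac{d}{d\tau}\int_{S_\tau}f=\int_{S_\tau}(Lf+f\tr\chi)$, that $Lr=-1$, and that $\Delta_{\gs}u$ has integral zero on $S_\tau$. It follows that
\[
\frac d{d\tau}\int_{S_\tau}\Big(\frac{\underline Lu}r+\frac u{r^2}\Big)=-\int_{S_\tau}\frac{\cL u}r+O(\mathfrak e)\int_{S_\tau}\Big(\frac{|\p u|}r+\frac{|u|}{r^2}\Big).
\]
The integral on the left tends to $4\pi u(\bp)$ as $\tau\to t$. Integrating over $[\tau_0,t]$ proves the lemma.
\end{proof}

\subsection{Estimates for the Averages}

\begin{lemma}[Averages over cone sections]\label{L:A}
Uniformly in $\tau$, with the mixed norms taken over $(\tau,1]\times\Ball_1$,
\[
\|\mathcal A_\tau f\|_{L^2L^q}\lesssim\|f\|_{L^2(\Ball_{10})},\qquad\big\|(t-\tau)^{-1}\mathcal A_\tau|f|\big\|_{L^2L^q}\lesssim\|f\|_{H^1(\Ball_{10})} .
\]
\end{lemma}

\begin{proof}
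We begin with the second bound. With $r=t-\tau$, the trace inequality gives
\[
r^{-1}\mathcal A_\tau|f|(\bp)\lesssim\int_{|y-x|\le2r}\big(r^{-3}|f|+r^{-2}|\nabla f|\big)\,dy .
\]
By Young's inequality and $H^1\subset L^6$, the $L^q_x$ norm of the right side is $\lesssim r^{3/q-1/2}\|f\|_{H^1}$. This is square integrable in $t$.

For the first bound, let $r\le1$ be dyadic. Cut the region $r/2\le t-\tau\le r$ into pieces $\mathcal K$ by a grid of space-time cubes of side $c_0r$, where $c_0$ is a small constant. It suffices to prove that
\begin{equation}\label{AK}
\|\mathcal A_\tau f\|_{L^2L^q(\mathcal K)}\lesssim r^{3/q}\|f\|_2 .
\end{equation}
Indeed, the left side involves $f$ only on a ball of radius $O(r)$, so the squares can be summed over $\mathcal K$ and then over $r$.

\emph{Step 1: Duality.} Fix $x$ and vary the time $t$ of the vertex. Gauss's lemma gives
\[
\bn\cdot\p_t\,\gamma(\tau;(t,x),\omega)=-1+O(\eta).
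\]
So the spheres $S_\tau(t,x)$ expand with normal speed $\approx1$, and they foliate a region of space. Let $\mathsf t_x(y)$ be the value of $t$ for which $y\in S_\tau(t,x)$. Then $\nabla\mathsf t_x=-(1+O(\eta))\bn$, and $dy\approx r^2\,dt\,d\omega$. For $f\ge0$, and $\phi\ge0$ supported in $\mathcal K$, this gives
\[
\int\phi\,\mathcal A_\tau f\,d\bp\approx\int f\,\Phi\,dy,\qquad\Phi(y):=\frac1r\int\phi(\mathsf t_x(y),x)\,dx .
\]
We claim that
\begin{equation}\label{TT}
\|\Phi\|_2^2\lesssim\iint\frac{\phi(\bp)\,\phi(\bp')}{|\bp-\bp'|}\,d\bp\,d\bp' .
\end{equation}
Since $q>6$, the $L^{q/2}(\R^3)$ norm of $(|d|+|x|)^{-1}$ is $C|d|^{6/q-1}$. By Young's inequality in $x$ and then in $t$, the right side of \eqref{TT} is $\lesssim r^{6/q}\|\phi\|^2_{L^2L^{q'}}$. So \eqref{TT} implies \eqref{AK}.

To prove \eqref{TT}, expand the square. In the second factor use the coordinates $y=y(\omega):=\gamma(\tau;\bp',\omega)$, where $\bp'=(t',x')$. With $\Theta(\omega):=\mathsf t_x(y(\omega))$, we obtain
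\[
\|\Phi\|^2_2\approx\int\phi(\bp')\iint\phi(\Theta(\omega),x)\,d\omega\,dx\,d\bp' .
\]
Step 2 will show that $\nabla\Theta(\omega)=0$ only if the curve $\gamma(\cdot\,;\bp',\omega)$ passes through $x$. This happens for a null set of $(\omega,x)$. By the coarea formula, it therefore suffices to show that
\begin{equation}\label{level}
\int_{\{\Theta=t\}}\frac{dl}{|\nabla\Theta|}\lesssim\frac1{|\bp-\bp'|}
\end{equation}
for $\bp=(t,x)\in\mathcal K$ with $t\ne t'$ and $x\notin S_t(\bp')$.

\emph{Step 2: The gradient of $\Theta$.} Put $w(\omega):=x-\gamma(t;\bp',\omega)$, so that $|w|\lesssim c_0r$. Suppose that $\Theta(\omega)=t$. Then two null geodesics leave the point $(\tau,y(\omega))$, one through $\bp'$ and one through $\bp$. Let $\bn_1$ and $\bn_2$ be their vectors $\bn$ at that point. At a vertex, the map from the direction parameter to $\bn$ is $O(\eta)$-close to the identity in $C^1$. So \eqref{bilip}, applied to the cone with vertex $(\tau,y(\omega))$, gives
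\[
w=(t-\tau)(\bn_2-\bn_1)+O(\eta|w|).
\]
In particular $|\bn_2-\bn_1|\lesssim c_0$. Since $\bn_1\cdot(\bn_2-\bn_1)=-\frac12|\bn_2-\bn_1|^2$ and $\bn_1=\omega+O(\eta)$, we get
\begin{equation}\label{tang}
|w\cdot\omega|\lesssim(c_0+\eta)|w| .
\end{equation}
Let $e$ be a unit tangent vector of $\Sph$ at $\omega$. Then $\p_ey=-(t'-\tau)(e+O(\eta))$ and $\bn_1\cdot\p_ey=0$. Therefore
\begin{equation}\label{dTheta}
\p_e\Theta=-(1+O(\eta))\,(\bn_2-\bn_1)\cdot\p_ey=\frac{t'-\tau}{t-\tau}\big(w\cdot e+O(\eta|w|)\big).
\end{equation}

\emph{Step 3: Each meridian meets the level set at most once.} Let $\omega_0$ minimize $|w|$ over $\Sph$, and let $d:=t-t'$. The vector $w(\omega_0)$ is normal to $S_t(\bp')$, so $w(\omega_0)=\rho(\omega_0+O(\eta))$ for some real $\rho\ne0$. Let $(\vartheta,\varphi)$ be polar coordinates on $\Sph$ with pole $\omega_0$. By \eqref{bilip} and the minimality of $\omega_0$,
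\begin{equation}\label{w}
|w(\omega)|\gtrsim|d|\vartheta+|\rho|\gtrsim|\bp-\bp'|\sin\vartheta,\qquad w(\omega)=(d+\rho)\,\omega_0-d\cdot\omega+O(\eta|w(\omega)|).
\end{equation}
On $\{\Theta=t\}$, \eqref{tang} says that $w$ is almost tangent to $\Sph$. Projecting the second formula in \eqref{w} to the tangent plane gives
\[
w=-(d+\rho)\sin\vartheta\;e_\vartheta+O\big((c_0+\eta)|w|\big).
\]
By \eqref{dTheta}, the derivative $\p_\vartheta\Theta$ has the sign of $-(d+\rho)$ at every point of $\{\Theta=t\}$. Moreover, $|\p_\vartheta\Theta|\approx|w|\gtrsim|\bp-\bp'|\sin\vartheta$ there.

Thus, as $\omega$ moves along a meridian, the point $y(\omega)$ always crosses the closed surface $S_\tau(\bp)$ in the same direction. Hence it crosses at most once. The left side of \eqref{level} is therefore the integral of $\sin\vartheta/|\p_\vartheta\Theta|$ over a subset of $\{0\le\varphi<2\pi\}$. This proves \eqref{level}.
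\end{proof}

\subsection{Proof of Theorem \ref{T:local}}
Take the $L^2L^q([\frac12,1]\times\Ball_1)$ norm in Lemma \ref{L:K}. By Minkowski's inequality and Lemma \ref{L:A}, for each $\tau_0\in[0,\frac14]$ this norm of $u$ is bounded by a constant times
\[
\|(u,\p u)(\tau_0)\|_{L^2(\Ball_{10})}+\int_0^1\Big(\|\cL u(\tau)\|_{L^2(\Ball_{10})}+\mathfrak e(\tau)\|(u,\p u)(\tau)\|_{L^2(\Ball_{10})}\Big)\,d\tau .
\]
Average over $\tau_0$ and use $\|\mathfrak e\|_{L^2}\lesssim1$. Time reflection gives the same bound on $[0,\frac12]\times\Ball_1$. This proves Theorem \ref{T:local}, and with it Theorem \ref{T:main}. \qed

\section{Ill-Posedness below the Threshold}\label{S:ill}

This section is independent of Sections \ref{S:boot}--\ref{S:geo}. Here $c$ denotes the sound speed at $\bar\Psi$.

\subsection{Variables and a Stability Estimate}
Near $\bar\Psi$ we use the variables
\[
U=(\pi,\mathbf v,s-\bar s),\qquad\pi:=\frac{p-\bar p}{c\,\bar n\bar H},\qquad\mathbf v:=\frac{\vec V}{\bar H},
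\]
and we again write the system as $\p_tU+A^j(U)\p_jU=0$. Its linearization at $U=0$ is
\[
\p_t\pi+c\operatorname{div}\mathbf v=0,\qquad\p_t\mathbf v+c\nabla\pi=0,\qquad\p_ts=0 .
\]
Let $\mathsf c(U)$ be the largest eigenvalue of $A^1(U)$. For flow in the $x_1$ direction, it is the relativistic sum of the fluid speed and the local sound speed. At $U=0$ its right and left eigenvectors are $\mathbf r=(1,1,0,0,0)$ and $\mathbf l=\mathbf r/2$, and $d\mathsf c[\,\cdot\,]=\mathbf l\cdot dA^1[\,\cdot\,]\mathbf r$. Condition \eqref{gnl} says that $\Gamma:=d\mathsf c[\mathbf r]/c\ne0$.

The derivatives of $\mathsf c$ at $0$ with respect to $s$ and $\mathbf v_1$ are $\p c/\p s|_p$ and $1-c^2$. So we can fix a vector $\mathbf e$ with $d\mathsf c[\mathbf e]=c$ which points along the $s$ axis in case (a), and along the $\mathbf v_1$ axis in case (b).

\begin{lemma}[Stability]\label{L:stab}
There are a neighborhood $\mathcal U$ of $0$ and a constant $C_2$ with the following property. Let $U$ be an $H^N$ solution, let $\Uap$ be smooth, and put $\mathsf R:=\p_t\Uap+A^j(\Uap)\p_j\Uap$. Let $t_1\le1/C_2$, and suppose that $U$ and $\Uap$ take values in $\mathcal U$ on the set $\{0\le t\le t_1,\ |x|\le3-C_2t\}$. Then
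\[
\|(U-\Uap)(t_1)\|_{L^2(\Ball_{3-C_2t_1})}\le C_2\,e^{C_2\|\nabla\Uap\|_{L^1L^\infty}}\Big(\|(U-\Uap)(0)\|_{L^2(\Ball_3)}+\|\mathsf R\|_{L^1L^2}\Big).
\]
\end{lemma}

\begin{proof}
The densities $\mathsf u=(\mathsf n,\mathsf ns,\mathsf m):=(nv^0,nsv^0,nHv^0\vec v)$ are coordinates near $\bar\Psi$. In them, the system takes the conservation form $\p_t\mathsf u+\p_j\mathsf f^j(\mathsf u)=0$. For every constant $\Lambda$, the function
\[
\mathsf E:=nH(v^0)^2-p+\Lambda\mathsf n(s-\bar s)^2=\varrho(\mathsf n,s)+\frac{|\mathsf m|^2}{2nH}+O(|\mathsf m|^4)+\Lambda\mathsf n(s-\bar s)^2
\]
obeys a further conservation law $\p_t\mathsf E+\p_j\mathsf q^j=0$. At $\bar\Psi$, the Hessian of $\mathsf n(s-\bar s)^2$ in the variables $(\mathsf n,\mathsf ns)$ is nonnegative, and it vanishes only in the direction of constant $s$. In that direction, $\p_n^2\varrho=c^2H/n>0$. So $\mathsf E$ is uniformly convex near $\bar\Psi$ if $\Lambda$ is large.

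We now follow \cite[Chapter 5]{Dafermos}. Let $\tilde{\mathsf u}$ correspond to $\Uap$, and let $\widetilde{\mathsf R}=O(|\mathsf R|)$ be its residual in the conservation laws. Let $\mathsf E_{\rm rel}$ and $\mathsf f^j_{\rm rel}$ be the remainders in the first-order Taylor expansions of $\mathsf E(\mathsf u)$ and $\mathsf f^j(\mathsf u)$ at $\tilde{\mathsf u}$. Let $\mathsf q^j_{\rm rel}:=\mathsf q^j(\mathsf u)-\mathsf q^j(\tilde{\mathsf u})-\mathsf E'(\tilde{\mathsf u})(\mathsf f^j(\mathsf u)-\mathsf f^j(\tilde{\mathsf u}))$. The chain rule holds for $H^N$ solutions, and it gives
\[
\p_t\mathsf E_{\rm rel}+\p_j\mathsf q^j_{\rm rel}=-\mathsf E''(\tilde{\mathsf u})[\p_j\tilde{\mathsf u},\mathsf f^j_{\rm rel}]-\mathsf E''(\tilde{\mathsf u})[\widetilde{\mathsf R},\mathsf u-\tilde{\mathsf u}].
\]
Here $|\mathsf q_{\rm rel}|+|\mathsf f_{\rm rel}|\lesssim\mathsf E_{\rm rel}\approx|U-\Uap|^2$. Integrate over the truncated cone and apply Gr\"onwall's inequality.
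\end{proof}

\subsection{Choice of Parameters}
Choose $m$ with $N-\frac32<m<\frac2{\sigma+1}$. Then $\frac12<m<\frac23$. In case (b) we take $m$ so close to $N-\frac32$ that $5(1-m)>N$; this is possible because $N<25/12$. For large $\lambda$, put
\[
\mu:=\lambda^m,\qquad\hbar:=\mu/\lambda,\qquad a:=\lambda^{1/2-N}\mu,\qquad\varepsilon:=a/\hbar^2,\qquad R:=\lambda^{m_0}.
\]
Below, $R^C$ denotes a bounded power of $R$. If $m_0>0$ is small enough, then as $\lambda\to\infty$,
\begin{equation}\label{limits}
\varepsilon\to0,\qquad a\lambda\to\infty,\qquad R^C\lambda\hbar^3\to0,\qquad R^C\hbar^2\mu^{\sigma-1}\to0,
\end{equation}
and in case (b) also $R^C\hbar^5\lambda^N\to0$. We use the variables
\[
\vartheta:=\lambda(x_1-ct),\qquad y:=\mu(x_2,x_3),\qquad z:=c\lambda\hbar^2t .
\]
The amplitude $a$ is chosen so that $\|af(\vartheta,y)\|_{L^2_x}=\lambda^{-N}\|f\|_{L^2}$. We write $k$ for the Fourier variable dual to $\vartheta$.

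\subsection{The Profile}
The profile will approximately solve an equation of Khokhlov--Zabolotskaya type with a potential:
\begin{equation}\label{KZ}
\mathcal P[u]:=\p_zu+\tfrac12\p_\vartheta^{-1}\Delta_yu+\tfrac12K(z)|y|^2\p_\vartheta u+\varepsilon\Gamma u\,\p_\vartheta u=0 .
\end{equation}

\begin{lemma}[A waveguide that reproduces Burgers' equation]\label{L:profile}
Let $w(\tau,\vartheta,y)$ be a smooth, compactly supported solution of $\p_\tau w+\Gamma w\p_\vartheta w=0$ on $[0,\tau_1]$. There is a constant $C_w$ with the following property. For each $\eta>0$ there are a smooth periodic function $K$ and constants $k_0,C_\eta>0$ such that, for all small $\varepsilon$, there is a smooth real function $u(z,\vartheta,y)$ on an interval $[0,z_1]$, with $z_1\le C_\eta/\varepsilon$, which satisfies:
\begin{enumerate}
\item $u$ has Fourier support in $|k|\ge k_0$, and $u,\p_zu,\p_z^2u$ are bounded in the Schwartz space, uniformly in $z$ and $\varepsilon$;
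\item $\int_0^{z_1}\|\mathcal P[u]\|_2\,dz\le\eta$ and $\varepsilon\int_0^{z_1}\|\p_\vartheta u\|_\infty\,dz\le C_w$;
\item $\||k|^N\hat u(0)\|_2\le\||k|^N\hat w(0)\|_2$, and $\|\mathsf g(k)\hat u(z_1)\|_2\ge\|\mathsf g(k)\hat w(\tau_1)\|_2-\eta\|\mathsf g\|_\infty$ for every bounded $\mathsf g$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $w^\flat$ be obtained from $w$ by a smooth even Fourier cutoff in $k$, with values in $[0,1]$, which vanishes for $|k|\le k_0$ and equals $1$ for $|k|\ge2k_0$. As $k_0\to0$, $w^\flat\to w$ and $\p_\tau w^\flat\to\p_\tau w$ in every Sobolev space, uniformly in $\tau$.

Let $\mathcal H:=\frac12\p_\vartheta^{-1}\Delta_y+\frac12|y|^2\p_\vartheta$. At frequency $k$, in the variable $|k|^{1/2}y$, this operator is $i\operatorname{sgn}k$ times the planar harmonic oscillator, whose eigenvalues are the positive integers. So $e^{-\varphi\mathcal H}$ is unitary, $2\pi$-periodic in $\varphi$, and commutes with multipliers in $k$. It acts smoothly on Schwartz functions with Fourier support in $|k|\ge k_0$.

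Let $\rho(\varphi)>0$ be smooth and $2\pi$-periodic, with $\int_0^{2\pi}\rho\,d\varphi=1$. Relate $\varphi$ to $z$ and $\tau$ by
\[
dz=\rho^2\,d\varphi,\qquad d\tau=\varepsilon\rho\,d\varphi,
\]
with all three variables vanishing together. Let $z_1$ correspond to $\tau_1$, so that $z_1\le\tau_1\max\rho/\varepsilon$. With dots denoting $z$-derivatives, define
\begin{gather*}
K:=\rho^{-4}-\ddot\rho/\rho,\qquad\tilde u(\varphi):=e^{-\varphi\mathcal H}w^\flat(\tau(\varphi)),\\
u(z,\vartheta,y):=\frac1\rho\,\tilde u\Big(\varphi,\ \vartheta+\frac{\dot\rho}{2\rho}|y|^2,\ \frac y\rho\Big).
\end{gather*}
The last formula is the classical lens transform (see \cite{Carles}). It is an $L^2$ isometry and commutes with multipliers in $k$. Thus property 1 holds, and so does property 3 if $k_0$ is small. By direct differentiation,
\[
\mathcal P[u]=\rho^{-3}\big(\p_\varphi\tilde u+\mathcal H\tilde u+\varepsilon\Gamma\rho\,\tilde u\,\p_\vartheta\tilde u\big),
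\]
where the right side is evaluated at the transformed point.

Define the continuous periodic functions
\begin{align*}
f_1(\varphi)&:=\sup_\tau\big\|e^{-\varphi\mathcal H}\p_\tau w^\flat+\Gamma\,(e^{-\varphi\mathcal H}w^\flat)\,\p_\vartheta(e^{-\varphi\mathcal H}w^\flat)\big\|_2,\\
f_2(\varphi)&:=\sup_\tau\|\p_\vartheta e^{-\varphi\mathcal H}w^\flat\|_\infty .
\end{align*}
They do not depend on $\rho$ or $\varepsilon$. The variable $\varphi$ runs through at most $\tau_1/\varepsilon+1$ periods. Hence the two quantities in property 2 are at most
\[
(\tau_1+\varepsilon)\int_0^{2\pi}\rho f_j\,d\varphi,\qquad j=1,2 .
\]
As $k_0\to0$, we have $f_1(0)\to0$ by Burgers' equation, and $f_2(0)\to\sup_\tau\|\p_\vartheta w\|_\infty$. Choose first $k_0$ small, and then $\rho$ close to the Dirac mass at $\varphi=0$. This gives property 2 with $C_w=(\tau_1+1)(\sup_\tau\|\p_\vartheta w\|_\infty+1)$.
\end{proof}

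\subsection{The Approximate Solution}
Fix $w$ and $\eta$, and take $K$ and $u$ from Lemma \ref{L:profile}. In this subsection, $O(\cdot)$ and $o(1)$ refer to $\lambda\to\infty$ with $w$ and $\eta$ fixed. The time $t_1$ that corresponds to $z_1$ satisfies $t_1=O(1/(a\lambda))=o(1)$.

\paragraph{The waveguide.} Let $\chi$ be smooth, with values in $[0,1]$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put
\[
\psi(x_1,y):=\tfrac12K(\lambda\hbar^2x_1)\big(\tfrac13y_1^3+y_1y_2^2\big)\,\chi(|y|/R)\,\chi(|x_1|).
\]
Then $\p_{y_1}\psi=\frac12K(\lambda\hbar^2x_1)|y|^2$ for $|y|\le R$ and $|x_1|\le1$. In case (a), let $U^g:=\hbar^2\p_{y_1}\psi\,\mathbf e$. In case (b), let
\[
U^g:=\hbar^2|\mathbf e|\,\big(0,\ \p_{y_1}\psi,\ -\mu^{-1}\p_{x_1}\psi,\ 0,\ 0\big),
\]
whose velocity is divergence free. In both cases $U^g=\hbar^2\p_{y_1}\psi\,\mathbf e+O(R^C\hbar^3)$. Each $x_1$-derivative costs a factor $\mu\hbar$, each other derivative costs a factor $\mu$, and the support has volume $O(R^2\mu^{-2})$. By \eqref{limits},
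\begin{equation}\label{Ug}
\|U^g\|_{H^\sigma}+\|\nabla U^g\|_{C^{\sigma-2}}=O(R^C\hbar^2\mu^{\sigma-1})=o(1).
\end{equation}

In case (a), $U^g$ is a fluid at rest at constant pressure, so it is an exact stationary solution. In case (b), $A^j(0)\p_jU^g=0$. Moreover, parallel shear flows are exact solutions, so $A^j(U)\mathbf e=0$ for $j=2,3$ whenever $U$ is a multiple of $\mathbf e$. It follows that $A^j(U^g)\p_jU^g=O(R^C\mu\hbar^5)$. Thus, in both cases,
\begin{equation}\label{Rg}
\|A^j(U^g)\p_jU^g\|_2=o(\lambda^{-N}).
\end{equation}

\paragraph{The wave.} We use the usual expansion of diffractive geometric optics:
\[
\Uap:=U^g+a\big(u\,\mathbf r+\hbar U^{(1)}+\hbar^2U^{(2)}\big)(z,\vartheta,y),\qquad U^{(1)}:=(0,0,\p_\vartheta^{-1}\nabla_yu,0).
\]
Let $\mathsf R$ be its residual, and expand $(a\lambda)^{-1}(\mathsf R-A^j(U^g)\p_jU^g)$ in powers of $\hbar$, recalling that $a=\varepsilon\hbar^2$. The terms of orders $1$ and $\hbar$ vanish by the choice of $\mathbf r$ and $U^{(1)}$. The term of order $\hbar^2$ is $(A^1(0)-c)\p_\vartheta U^{(2)}+\mathsf S$, where
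\[
\mathsf S:=c\,\p_zu\,\mathbf r+\big(c\,\p_\vartheta^{-1}\Delta_yu,0,0,0,0\big)+\tfrac12K(z)|y|^2\p_\vartheta u\;dA^1[\mathbf e]\mathbf r+\varepsilon u\,\p_\vartheta u\;dA^1[\mathbf r]\mathbf r .
\]
Here we have replaced $\p_{y_1}\psi$ by $\frac12K(z)|y|^2$. This changes $\mathsf S$ by $O(\hbar)$ in $L^2$, because $\lambda\hbar^2x_1=z+\hbar^2\vartheta$, $t\le t_1=o(1)$, and $u$ is a Schwartz function.

We have $\mathbf l\cdot\mathsf S=c\,\mathcal P[u]$. The matrix $A^1(0)-c$ is invertible on the kernel of $\mathbf l$, and $\mathsf S$ is the $\vartheta$-derivative of a Schwartz function. So we may define
\[
U^{(2)}:=-(A^1(0)-c)^{-1}\p_\vartheta^{-1}\big(\mathsf S-c\,\mathcal P[u]\,\mathbf r\big).
\]
Then $U^{(2)}$ and $\p_zU^{(2)}$ are bounded in the Schwartz space.

All remaining terms of the expansion are $O(R^C\hbar^3)$ in $L^2_{\vartheta,y}$. This includes the term $(a\lambda)^{-1}(A^j(\Uap)-A^j(U^g))\p_jU^g$. By \eqref{limits}, \eqref{Ug}, \eqref{Rg} and Lemma \ref{L:profile}, on $[0,t_1]$ we obtain
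\begin{equation}\label{resid}
\|\mathsf R\|_{L^1L^2}\le(2\eta+o(1))\lambda^{-N},\qquad\|\nabla\Uap\|_{L^1L^\infty}\le2C_w/c+o(1).
\end{equation}

\subsection{Proof of Theorem \ref{T:ill}}
In this proof, $C_3$ denotes a large constant that depends only on $N$, $\bar\Psi$ and the equation of state.

\emph{Choice of $w$.} Take $w(0)=f(\vartheta)\chi(|y|)$, where $f\in C_c^\infty(\R)$ is nonzero and so small that $\|w(0)\|_{H^N}\le\epsilon/C_3$. The solution of Burgers' equation is smooth up to the finite time $\tau_*=1/\max(-\Gamma f')$. For $|y|\le1$ it is independent of $y$, and $\sup_\vartheta|\p_\vartheta w|\to\infty$ as $\tau\to\tau_*$. Its $L^2$ norm is conserved and $N>3/2$, so $\||k|^N\hat w(\tau)\|_2\to\infty$. Fix $\tau_1<\tau_*$ and $k_1$ such that
\[
\|\mathsf g(k)\hat w(\tau_1)\|_2\ge C_3/\epsilon+1,\qquad\text{where }\mathsf g(k):=|k|^N1_{|k|\le k_1}.
\]
We then choose $\eta$ small, and finally $\lambda$ large.

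\emph{The data.} Let $\Psi_0$ correspond to $U^{\rm in}:=U^g+a(u\,\mathbf r+\hbar U^{(1)})|_{t=0}$. The velocity in the second term is the gradient of $a\lambda^{-1}\p_\vartheta^{-1}u$, and its entropy component is zero. So only $U^g$ contributes to $\Xi$, and the entropy is constant in case (b). The $H^N$ norm of the second term is at most $2\||k|^N\hat u(0)\|_2+o(1)$. By \eqref{Ug}, $\|\Psi_0\|_{N,\sigma,\sigma-2}\le\epsilon$.

\emph{Part 1.} We prove slightly more. Suppose that $\Psi$ is an $H^N$ solution on $[0,\epsilon]$ with
\begin{equation}\label{contra}
\|\Psi(0)-\Psi_0\|_{L^2(\Ball_3)}\le\lambda^{-N-1},\qquad\sup_t\|\Psi(t)-\bar\Psi\|_{H^N}\le1/\epsilon .
\end{equation}
As long as $U$ stays in $\mathcal U$ on the truncated cone, Lemma \ref{L:stab} and \eqref{resid} give, for $t\le t_1$,
\begin{equation}\label{close}
\|(U-\Uap)(t)\|_{L^2(\Ball_{3-C_2t})}\le(C'_w\eta+o(1))\lambda^{-N},
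\end{equation}
where $C'_w$ does not depend on $\eta$. In particular, $\Psi-\bar\Psi$ is $o(1)$ in $L^2$ on these balls. By interpolation with \eqref{contra}, it is also $o(1)$ in $L^\infty$ there. A continuity argument now shows that \eqref{close} holds up to the time $t_1<\epsilon$.

Let $\pi_1:=\chi(2|x|)\pi(t_1,x)$. The $\pi$ component of $U^g$ vanishes, so \eqref{close} gives $\|\pi_1-au(z_1)\|_2\le(C'_w\eta+o(1))\lambda^{-N}$. Keep only the frequencies $|\xi_1|\le k_1\lambda$, and use property 3 of Lemma \ref{L:profile}. We find
\[
\|\pi_1\|_{H^N}\ge\|\mathsf g(k)\hat w(\tau_1)\|_2-k_1^N\big(\eta+C_w'\eta+o(1)\big)>C_3/\epsilon .
\]
On the other hand, Moser's composition estimate and \eqref{contra} give $\|\pi_1\|_{H^N}\le C_3/\epsilon$. So no solution satisfies \eqref{contra}.

\emph{Part 2.} We may assume that $\epsilon$ is small. For $j\ge1$, let $\Psi_0^j$ and $\lambda_j$ be given by the construction above, with $2^{-j}\epsilon$ in place of $\epsilon$. Put
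\[
\Psi_0:=\bar\Psi+\sum_j(\Psi_0^j-\bar\Psi)(\cdot-x_j).
\]
Then $\|\Psi_0\|_{N,\sigma,\sigma-2}\le\epsilon$. Choose the points $x_j$ inductively, so far apart that on $x_j+\Ball_3$ the sum of the other terms has $L^2$ norm at most $\lambda_j^{-N-1}$. If this datum had an $H^N$ solution on some interval $[0,T]$, then for large $j$ a translate of that solution would satisfy \eqref{contra} for the $j$th construction. This is impossible. \qed

\section{The Non-relativistic Compressible Euler Equations}\label{S:nonrel}

\begin{theorem}[The non-relativistic case]
Consider the three-dimensional compressible Euler equations with density $n>0$, velocity $\vec v$, specific enthalpy $H$ and sound speed $c>0$. Put $\Psi:=(-H-\frac12|\vec v|^2,\vec v,s)$ and $\Xi:=(\curl\vec v,\nabla s)$. Then Theorem \ref{T:main} holds. Theorem \ref{T:ill} also holds, with the conditions $c<1$ and \eqref{gnl} replaced by $1+nc\,\p c/\p p|_s\ne0$.
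\end{theorem}

\begin{proof}
Let $B:=\vec v$ and $g^{-1}:=-\B\otimes\B+c^2\sum_i\p_i\otimes\p_i$. The equations
\[
\B\vec v+\nabla H=\theta\nabla s,\qquad\B H+c^2\operatorname{div}\vec v=0,\qquad\B s=0
\]
are then exactly \eqref{Vsys}, with $\theta$ in place of $\theta/v^0$. The system is symmetrizable \cite{Majda}, $g^{00}=-1$, and $G=c^2|\xi|^2>0$. The proof of Theorem \ref{T:main} uses nothing else about the equations.

In Section \ref{S:ill}, take $\pi:=(p-\bar p)/(c\bar n)$ and $\mathbf v:=\vec v$. The linearized system is unchanged. The eigenvalue $\mathsf c$ is now the ordinary sum of $v^1$ and the sound speed, so that $d\mathsf c[\mathbf r]=1+nc\,\p c/\p p|_s$. States at rest at constant pressure and parallel shear flows are again exact solutions. In Lemma \ref{L:stab}, use the densities $(n,ns,n\vec v)$, and add $\Lambda n(s-\bar s)^2$ to the total energy. The internal energy density has second derivative $c^2/n>0$ in $n$ at fixed $s$, so the convexity argument is the same. The rest of the proof is unchanged.
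\end{proof}

For example, let $p=n^\gamma$ with $\gamma\ge1$, and let $3/2<r<2$ and $2<N\le5/2$. The isentropic problem with density and velocity in $H^N$ and vorticity in $H^r$ is well-posed if $N>\frac32+\frac2{r+2}$, and ill-posed if $N<\frac32+\frac2{r+2}$.

\end{document}
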